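\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cr}{\mathrm{Cr}_{n,d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Crystalline ground states of radial pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The crystallization problem asks why particles that interact only through their mutual distances arrange themselves periodically at zero temperature. Its inverse form asks which periodic structures can arise in this way. We study both questions by connecting pair potentials with unlabeled rigidity theory. We prove that in every dimension $d\ge2$, almost every periodic point set, with any number of points per cell, is the ground state of a smooth radial pair potential of finite range. Neither periodicity nor density is imposed on the competing configurations, and crystallization persists under small perturbations of the potential. The same method gives, in every dimension $d\geq 2$, a radial pair potential for identical particles that has no periodic ground state.
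\end{abstract}

\section{Introduction}
Cold matter tends to be periodic, even when the forces between its particles single out no direction. Deriving this from energy minimization is the crystallization problem \cite{BL15}. The design of self-assembling materials leads to the converse task, in which a structure is given and an interaction is sought \cite{RST05,Tor09,CK09}. Both lead to the same question: which crystals can be forced by an interaction that sees nothing but distances?

A \emph{potential} is a continuous function $V:[0,\infty)\to\RR$ with compact support. A \emph{configuration} is a finite multiset $Y$ of points of $\RR^d$, called particles. A \emph{crystal} is a set
\[
X=\Lambda+\{p_1,\dots,p_n\},\qquad \Lambda=\ZZ a_1+\dots+\ZZ a_d,
\]
where the $a_k$ form a basis of $\RR^d$ and the $p_i$ are distinct modulo $\Lambda$. The parameters $(a,p)$ range over an open set $\Cr\subset\RR^{d(d+n)}$. We call $X$ \emph{generic} if these $d(d+n)$ numbers are algebraically independent over $\mathbb Q$, as is the case for almost every crystal. The energy of a configuration and the energy per particle of a crystal are
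\[
E_V(Y)=\sum_{\{y,y'\}\subset Y}V(|y-y'|),\qquad
e_V(X)=\frac1{2n}\sum_{i=1}^n\ \sum_{x\in X\setminus\{p_i\}}V(|x-p_i|).
\]

We say that $V$ \emph{crystallizes to} $X$ if, for every configuration $Y$, the excess $E_V(Y)-e_V(X)|Y|$ is at least a constant times the number of particles around which $Y$ does not resemble $X$ (Definition \ref{def:cryst}). In that case $X$ is the only crystal of least energy per particle, up to congruence. Moreover, a minimizer with $N$ particles resembles $X$, at any given scale and precision, around all but $O(N^{1-1/d})$ of them. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $n\geq 1$, and let $X\in\Cr$ be generic. There is a smooth potential $V$ that crystallizes to $X$. Moreover, fix $R'>0$ and a neighborhood of $X$ in $\Cr$. If $U$ is supported in $[0,R']$ and $\|U\|_{C^2}$ is small enough, then $V+U$ crystallizes to a crystal in that neighborhood.
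\end{theorem}

Thus crystallization holds for an open set of radial pair potentials in dimension three, and in every other dimension $d\geq2$. The crystals obtained come arbitrarily close to any prescribed one. The \emph{radial distribution} of a crystal records, for each $r>0$, the average number of points at distance $r$ from one of its points.

\begin{corollary}\label{cor:open}
For $d\ge2$, the space $\Cr$ has an open dense subset of full measure, for each member $X$ of which some smooth potential crystallizes to $X$. Each such $X$ is determined up to congruence by its radial distribution, among crystals with any number of points per cell.
\end{corollary}

Some crystals must be excluded, as Example \ref{ex:homometric} shows. In the other direction, rotation invariance and finite range do not imply periodicity, even for one species of particle.

\begin{theorem}\label{thm:aperiodic}
For every $d\ge2$ there are a smooth potential $V$ and a number $e<0$ such that $\min_{|Y|=N}E_V(Y)=eN+O(N^{1-1/d})$, while $e_V(X)>e$ for every crystal $X$.
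\end{theorem}

Our potentials have many narrow wells. We prove nothing about any classical potential, such as that of Lennard-Jones.

The method comes from the work of Beers, Harrington, Leygonie, Lim and Theran on persistent homology \cite{BHL24}. They read a barcode as an unlabeled list of edge lengths of a framework. Unlabeled global rigidity then excludes competitors with different combinatorics, and local rigidity governs nearby competitors. A radial energy is also a function of an unlabeled list of lengths, and we divide the problem in the same way. However, the theorem of Gortler, Theran and Thurston used there \cite{GTT19} is not available to us. A large piece of a crystal is never a generic point set, and a competitor may repeat a favorable length as often as it likes. We prove a substitute. Write $D(Y)$ for the set of distances between distinct points of $Y$.

\begin{theorem}\label{thm:unlabeled}
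Let $d\ge2$ and let $X$ be a generic crystal. There is a constant $C_X$ with the following property. If a set $Y\subset\RR^d$ lies in a ball of radius $\rho\ge1$, has more than $C_X\rho^{d^2/(d+1)}$ points, and satisfies $D(Y)\subset D(X)$, then $Y$ is congruent to a subset of $X$.
\end{theorem}

\subsection{Related Work}
In the plane, crystallization to the triangular lattice was proved by Heitmann and Radin for sticky disks \cite{HR80}, and by Theil for a class of smooth potentials \cite{The06}. B\'etermin, De Luca and Petrache obtained the square lattice \cite{BDP21}. In dimension three, Flatley and Theil obtained the face-centered cubic lattice with the help of a three-body term \cite{FT15}. At prescribed density, the $E_8$ and Leech lattices are universally optimal \cite{CKM22}. Also at prescribed density, S\"ut\H{o} found ground states of long-range potentials whose Fourier transform is nonnegative and compactly supported \cite{Sut05}; these are highly degenerate above a threshold density. We know of no earlier crystallization theorem for finite-range radial pair potentials that covers all dimensions, or a dense set of crystals in any one dimension $d\ge2$.

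For crystals, the inverse problem has been studied mostly by numerical optimization \cite{RST05,Tor09}. For finite targets, Cohn and Kumar gave a rigorous criterion in terms of the distance distribution \cite{CK09}. Theirs is the closest earlier work, and the idea of placing wells at the distances of the target is already present there. The second part of Corollary \ref{cor:open} extends a theorem of Wolpert on lattices \cite{Wol78}, and answers for generic crystals the question in the title of \cite{WT25}. Radin used aperiodic tiles to build lattice gases with several species and no periodic ground state \cite{Rad85}. Theorem \ref{thm:aperiodic} carries his construction over to identical particles in the continuum.

Reconstruction of finite generic point sets from unlabeled lengths is studied in \cite{BK04,GTT19,GGTZ24}. Our proof of Theorem \ref{thm:unlabeled} adapts Connelly's passage from affine maps to isometries \cite{Con05} and Erd\H{o}s's argument on integral distances \cite{Erd45}. Splitting the energy into a defect term and an elastic term follows \cite{The06}. Our treatment of the linear term in a perturbation is related to prestress stability \cite{CW96} and to the null Lagrangians of \cite{CDKM06}.

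\subsection{Plan of the Paper}
Section \ref{sec:prelim} collects what we need about ground states, generic crystals and frameworks. In Section \ref{sec:unlabeled} we prove Theorem \ref{thm:unlabeled}, and in Section \ref{sec:potential} we use it to construct the potential. Section \ref{sec:lower} bounds its energy from below, which gives Theorem \ref{thm:aperiodic} and the first part of Theorem \ref{thm:main}. Perturbations are treated in Section \ref{sec:perturb}, and Section \ref{sec:open} lists open questions. Three technical lemmas are placed in the appendix.

\section{Preliminaries}\label{sec:prelim}
Throughout, $d\ge2$, and $B(x,\ell)$ is the closed ball with center $x$ and radius $\ell$. Congruences may reverse orientation.

\subsection{Ground States}
\begin{definition}\label{def:cryst}
Let $\cX$ be a family of subsets of $\RR^d$, let $\ell>1$ and let $0<\eps<1$. An \emph{$(\ell,\eps)$-chart} at a particle $y\in Y$ is an injection $\phi:X\cap B(x,\ell)\to Y$, where $x\in X\in\cX$, such that
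\begin{enumerate}
\item $\phi(x)=y$, and $\phi$ differs pointwise by at most $\eps$ from an isometry of $\RR^d$;
\item the image of $\phi$ contains every particle at distance less than $\ell-1$ from $y$.
\end{enumerate}
A particle without such a chart is a \emph{defect}, and $b_{\ell,\eps}(Y,\cX)$ is the number of defects. A potential $V$ \emph{crystallizes to} a crystal $X$ if for all $\ell,\eps$ there is $c>0$ such that every configuration $Y$ satisfies
\begin{equation}\label{eq:cryst}
E_V(Y)\ge e_V(X)|Y|+c\,b_{\ell,\eps}(Y,\{X\}).
\end{equation}
\end{definition}

This implies the usual forms of crystallization.

\begin{lemma}\label{lem:consequences}
Suppose that $V$ crystallizes to $X$, and let $Y_N$ minimize $E_V$ among configurations of $N$ particles.
\begin{enumerate}
\item We have $E_V(Y_N)=e_V(X)N+O(N^{1-1/d})$, and $b_{\ell,\eps}(Y_N,\{X\})=O(N^{1-1/d})$ for all $\ell,\eps$. Suitable congruent copies of the $Y_N$ converge locally to $X$.
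\item A crystal $X_1$ with $e_V(X_1)\le e_V(X)$ is congruent to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $N$ points of $X$ closest to the origin have energy $e_V(X)N+O(N^{1-1/d})$. With \eqref{eq:cryst} this gives both estimates. Letting $\ell\to\infty$ and $\eps\to0$ slowly gives the convergence.

If $X_1$ had a defect, then its intersections with large cubes would have a positive proportion of defects, contradicting \eqref{eq:cryst}. So a fixed point of $X_1$ has charts for all $\ell,\eps$. We may center them at one of the $p_i$. A subsequence of the corresponding isometries converges to one that maps $X$ onto $X_1$.
\end{proof}

\begin{example}\label{ex:homometric}
The sets $\{0,1,3,4\}$ and $\{0,1,2,5\}$ have the same differences modulo $8$, with multiplicities; such pairs go back to Patterson \cite{Pat44}. Add $8\ZZ$ to each and take the product with $(10\ZZ)^{d-1}$. The resulting crystals have the same energy for every $V$. They are not congruent, because only the second has a point with two neighbors at distance $1$. Hence no potential crystallizes to either.
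\end{example}

\subsection{Generic Crystals}
Let $X$ be generic and put $r_0=\min D(X)$. Each $v\in X-X$ is an integer combination of the $a_k$ and $p_i$ with a unique \emph{coefficient vector}. A polynomial relation over $\mathbb Q$ that holds for the parameters of $X$ holds for all parameters.

\begin{lemma}\label{lem:labels}
If $v,v'\in X-X$ have the same length, then $v'=\pm v$. Any family of parallel nonzero vectors in $X-X$ consists of integer multiples of one vector in $X-X$.
\end{lemma}

\begin{proof}
The identity $|v|^2=|v'|^2$ persists when all the $a_k$ and $p_i$ lie on a line. It then says that two linear forms have the same square, so the coefficient vectors agree up to sign.

Since $d\ge2$, independent coefficient vectors give nonparallel vectors for some parameters, and hence for $X$. So the coefficient vectors of a parallel family are integer multiples of one primitive vector. Either that vector represents an element of $\Lambda$, or the members of the family have the form $\lambda+p_i-p_j$ with $i\neq j$, and their coefficient vectors are already primitive.
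\end{proof}

\begin{lemma}\label{lem:symmetry}
Let $O\subset X$ affinely span $\RR^d$ and meet at least $\min(n,3)$ of the cosets $\Lambda+p_i$. If an isometry $g$ maps $O$ into $X$, then $gX=X$ and $g(x)=\pm x+c$. If the sign is $+$, then $c\in\Lambda$.
\end{lemma}

\begin{proof}
Let $T$ be the linear part of $g$. By Lemma \ref{lem:labels}, $Tv=\pm v$ for each $v\in O-O$. Fix $x_0\in O$. If nonzero vectors $x-x_0$ and $x'-x_0$ had opposite signs, then $x-x'$ would have neither sign. So $T=\pm I$, which settles the case $n=1$.

Let $n\ge2$, and suppose $O$ meets the cosets of $p_i$ and $p_j$, where $i\ne j$. Modulo $\Lambda$, the difference $p_i-p_j$ determines $(i,j)$. If $T=I$, it follows that $g$ preserves both cosets, so $c\in\Lambda$. If $T=-I$, then $g$ exchanges them. This cannot hold for all pairs among three cosets, so $n=2$ and again $gX=X$.
\end{proof}

\subsection{Rigidity Theory}
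A \emph{framework} is a finite graph with an injective placement $z$ of its vertices in $\RR^d$. Ours will always affinely span $\RR^d$. We write $|e|_z$ for the length of an edge $e$. A \emph{displacement} $u$ assigns a vector to each vertex. Its \emph{strain} is the first-order change in the edge lengths,
\[
\partial u(\{x,x'\})=\frac{\langle u(x)-u(x'),\,z(x)-z(x')\rangle}{|z(x)-z(x')|}.
\]
A \emph{stress} is a function on the edges that is orthogonal to every strain. A displacement is \emph{trivial} if $u=Az+c$ with $A$ skew-symmetric. A framework is \emph{infinitesimally rigid} if only trivial displacements have zero strain. This is an open condition on $z$, and it holds when the graph is complete.

\section{Unlabeled Rigidity of Crystals}\label{sec:unlabeled}
Some hypothesis on the size of $Y$ is needed in Theorem \ref{thm:unlabeled}.

\begin{example}
A rectangle with sides $3|a_1|$ and $4|a_1|$ has all its distances in $D(X)$. It is not congruent to a subset of $X$, where these lengths occur only in the direction of $a_1$. A similar obstruction appears in \cite{GGTZ24}.
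\end{example}

\begin{proof}[Proof of Theorem \ref{thm:unlabeled}]
Distinct points of $Y$ are at least $r_0$ apart. By Lemma \ref{lem:hypersurface}, and since $d^2/(d+1)>d-1$, we can take $C_X$ so large that no nonzero polynomial of degree at most four vanishes on $Y$. Translate $Y$ so that it contains $0$. For $y,y'\in Y$ choose $v_{yy'}\in X-X$ of length $|y-y'|$. It is unique up to sign.

\emph{Step 1: deforming the metric.} For a quadratic form $q$ on $\RR^d$, define a symmetric matrix indexed by $Y$:
\[
G(q)_{yy'}=\tfrac12\big(q(v_{0y})+q(v_{0y'})-q(v_{yy'})\big).
\]
For the Euclidean form $q_0$ this is the Gram matrix of $Y$, which is positive semidefinite of rank $d$. With the coefficient vectors held fixed, the minors of $G(q_0)$ of order $d+1$ are rational polynomials in $(a,p)$. By genericity they vanish identically. Replacing $(a,p)$ by its image under a linear map shows that $G(q)$ has rank at most $d$ for every positive definite $q$.

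Now let $q$ be arbitrary. For small $|t|$, the matrix $G(q_0+tq)$ has $d$ positive eigenvalues and rank at most $d$, so it is positive semidefinite. Suppose $\sum_y c_yy=0$. Then $c^TG(q_0+tq)c=t\,c^TG(q)c$ is nonnegative for both signs of $t$, and so it is zero. Semidefiniteness gives $G(q_0+tq)c=0$, and hence $G(q)c=0$. Therefore there is a symmetric bilinear form $\Psi_q$ on $\RR^d$ with $G(q)_{yy'}=\Psi_q(y,y')$. It depends linearly on $q$, and $\Psi_q(y-y',y-y')=q(v_{yy'})$.

Apply this to the forms $q(z)=z_iz_j$. We obtain a symmetric $d\times d$ matrix $M(z)$, whose entries are quadratic forms in $z$, such that
\begin{equation}\label{eq:M}
M(y-y')=v_{yy'}v_{yy'}^T\quad(y,y'\in Y),\qquad \operatorname{tr}M(z)=|z|^2.
\end{equation}

\emph{Step 2: factoring $M$.} The $2\times2$ minors of $M$ are quartics that vanish on $Y$, so they are zero. Thus $M=h\,ww^T$, where $w$ is a vector of polynomials with no common factor and $h$ is a rational function. The products $w_iw_j$ have no common factor, so $h$ is a polynomial. Since the entries of $M$ are homogeneous of degree two, either $w$ is constant, or $w$ is linear and $h$ is constant.

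Suppose $w$ is constant. Then the $v_{yy'}$ are parallel, and Lemma \ref{lem:labels} gives $D(Y)\subset r\ZZ$ for some $r\ge r_0$. Let $y_1,y_2$ be a closest pair in $Y$, at distance $s$. Comparing volumes gives $s\le4\rho|Y|^{-1/d}$. The function $|y-y_1|-|y-y_2|$ takes at most $3s/r_0$ values $k$ on $Y$. In coordinates where $y_1=0$ and $y_2=(s,0,\dots,0)$, the level set of $k$ satisfies
\[
(2sz_1-s^2+k^2)^2=4k^2|z|^2.
\]
This equation is nontrivial because $d\ge2$. By Lemma \ref{lem:hypersurface},
\[
|Y|\le Cs\rho^{d-1}\le4C\rho^d|Y|^{-1/d},
\]
which contradicts the hypothesis if $C_X$ is large.

So $w$ is linear. By \eqref{eq:M}, $M(z)=(Tz)(Tz)^T$ for an orthogonal matrix $T$, and $T(y-y')=\pm v_{yy'}$. Replacing $Y$ by $TY$, we may assume that $Y-Y\subset X-X$.

\emph{Step 3: from differences to points.} Each $y\in Y\setminus\Lambda$ equals $p_i-p_j$ modulo $\Lambda$ for a unique pair $(i,j)$ with $i\neq j$. If two distinct pairs $(i,j)$ and $(k,l)$ occur, then $p_i-p_j-p_k+p_l\in X-X$. Comparing coefficient vectors gives $i=k$ or $j=l$. In a family of pairs, any two of which agree in one entry, either all first entries agree or all second entries agree. Hence $Y\subset p_i-X$ for some $i$, or $Y\subset X-p_j$ for some $j$.
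\end{proof}

\section{Pair Potentials Meet Rigidity Theory}\label{sec:potential}
One construction will serve for both Theorem \ref{thm:main} and Theorem \ref{thm:aperiodic}. Let $\cA$ be a finite alphabet with relations $M_1,\dots,M_d\subset\cA\times\cA$. Let $X=\Lambda+P$ be a generic crystal in which $P$ is partitioned into sets $P_\alpha$, $\alpha\in\cA$, of $m$ points each. A \emph{tiling} is a map $\tau:\Lambda\to\cA$ with $(\tau(\lambda),\tau(\lambda+a_k))\in M_k$ for all $\lambda$ and $k$. Put
\[
X_\tau=\bigcup_{\lambda\in\Lambda}(\lambda+P_{\tau(\lambda)}),\qquad \cX=\{X_\tau:\tau\text{ is a tiling}\}.
\]
We assume that one of the following holds.
\begin{itemize}
\item[(A)] There is one letter and $M_k=\cA\times\cA$. Then $\cX=\{X\}$.
\item[(B)] We have $m=1$, a tiling exists, and there is a map $\chi:\cA\to\ZZ/3$ such that $\chi(\beta)=\chi(\alpha)+1$ whenever $(\alpha,\beta)$ lies in some $M_k$.
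\end{itemize}
A point of $\lambda+P_\alpha$ has \emph{cell} $\lambda$ and \emph{letter} $\alpha$. For an integer $L\geq1$ put
\[
W=\Big\{\sum_kn_ka_k:\ n_k\in\ZZ,\ |n_k|\le L\Big\},\qquad Z=m|W|-1.
\]
Let $\rho$ be the largest distance between points of $X$ whose cells differ by an element of $W$. Then $\rho$ is comparable to $L$, while $|W|=(2L+1)^d$. We fix $L$ so large that $\rho\geq1$ and
\begin{enumerate}
\item $|W|>C_X(2\rho)^{d^2/(d+1)}$;
\item every subset of $X$ that meets each cell in $W$ affinely spans $\RR^d$;
\item every ball of radius $\rho/2$ contains $\lambda+\{0,a_1,\dots,a_d\}+P$ for some $\lambda\in\Lambda$.
\end{enumerate}
We also fix $R>4\rho$ with $R\notin D(X)$.

\begin{definition}
Two distinct points of $X$, with letters $\alpha$ and $\beta$, are \emph{incompatible} if they have the same cell and $\alpha\ne\beta$, or if their cells are $\lambda$ and $\lambda+a_k$ and $(\alpha,\beta)\notin M_k$. Otherwise they are \emph{compatible}. An \emph{allowed length} is a distance less than $R$ between compatible points. A \emph{bond length} is a distance between compatible points whose cells differ by an element of $W$. The \emph{star} of a point $y$ in a set $Y$ consists of $y$ and the points of $Y$ whose distance from $y$ is a bond length.
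\end{definition}

The distance between two points of $X$ determines whether they are compatible, and determines the difference of their cells up to sign. Indeed, if they lie in different cosets of $\Lambda$, then by Lemma \ref{lem:labels} the distance determines the pair up to translation by $\Lambda$. If they lie in one coset, it determines their difference $\pm\lambda$, and they are incompatible exactly when (B) holds and $\lambda=\pm a_k$ for some $k$. In particular, every star in $X_\tau$ has $Z+1$ points.

\begin{proposition}\label{prop:stars}
Let $Y\subset\RR^d$ be a nonempty set in which every distance less than $R$ is allowed. Then every star in $Y$ has at most $Z+1$ points. If all stars have $Z+1$ points, then $Y$ is congruent to a member of $\cX$.
\end{proposition}

\begin{proof}
First consider a star that is contained in $X$, with center in the cell $\lambda$. Its points have cells in $\lambda+W$. Points in a common cell have the same letter, so there are at most $m$ of them. Thus the star has at most $Z+1$ points, and in the case of equality it has $m$ points in each of these cells. It then satisfies the hypotheses of Lemma \ref{lem:symmetry}. In case (B) this uses the fact that three consecutive cells have different values of $\chi$.

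Now suppose that the star of $y\in Y$ has at least $Z+1$ points. The set $Y\cap B(y,2\rho)$ has diameter less than $R$. By Theorem \ref{thm:unlabeled}, some isometry $g_y$ maps it into $X$. This proves the first assertion.

For the second, call $y$ \emph{settled} if its star lies in $X$. After moving $Y$, some point is settled. If $y$ is settled, Lemma \ref{lem:symmetry} gives $g_yX=X$, and hence $Y\cap B(y,2\rho)\subset X$. So every point in the star of $y$ is settled. By induction, every cell has $m$ settled points. The balls of radius $2\rho$ about these points cover $\RR^d$, so $Y\subset X$. Points of $Y$ in equal or adjacent cells are compatible, and therefore $Y=X_\tau$ for a tiling $\tau$.
\end{proof}

Write $I_r=[r-\delta,r+\delta]$. Choose $\delta>0$ so that the intervals $I_r$, for $r\in D(X)\cup\{0,R\}$ with $r\le R$, are disjoint, and $I_R$ misses $D(X)$. Call a pair of particles a \emph{bond} if its length lies in $I_r$ for a bond length $r$. Call it \emph{forbidden} if its length is at most $R$ and lies in no $I_r$ with $r$ allowed. Every pair of length at most $r_0/2$ is forbidden. After decreasing $\delta$, we have the following property:
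\begin{equation}\label{eq:degree}
\text{in a configuration with no forbidden pair, each particle lies in at most $Z$ bonds.}
\end{equation}
Otherwise, as $\delta\to0$, we could pass to a limit of particles with $Z+1$ bonded neighbors. The limit would be a star with $Z+2$ points and only allowed distances, contradicting Proposition \ref{prop:stars}.

Let $f(Y)$ be the number of forbidden pairs. By Lemma \ref{lem:count}, there is $C_0$ such that at most $C_0f(Y)$ bonds meet a forbidden pair. Put $H=C_0+1$ and $\kappa=(H+2)/\delta^2$. For an allowed length $r$, let $J_r=1$ if $r$ is a bond length and $J_r=0$ otherwise. We fix a smooth potential $V$ such that
\begin{equation}\label{eq:V}
\begin{aligned}
&V(s)=-J_r+\kappa(s-r)^2&&\text{on $I_r$, for each allowed $r$},\\
&V\ge H&&\text{on the rest of }[0,R],\\
&V\ge0\ \text{ on }[R,R+\delta],&&V=0\ \text{ on }[R+\delta,\infty).
\end{aligned}
\end{equation}
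This is possible because the quadratics exceed $H$ at the ends of their intervals. Every $X_\tau$ has energy $-Z/2$ per particle.

\section{A Lower Bound}\label{sec:lower}
For later use we let the centers of the wells move. Choose a number $\hat r$ for each allowed $r$. Let $\hat V(s)=-J_r+\kappa(s-\hat r)^2$ on $I_r$, and let $\hat V=V$ elsewhere. It will not matter that $\hat V$ may be discontinuous. Put
\[
S(Y)=\sum_{r\text{ allowed}}\ \ \sum_{\{y,y'\}:\,|y-y'|\in I_r}\big(|y-y'|-\hat r\big)^2.
\]

\begin{proposition}\label{prop:lower}
For all $\ell,\eps$ there are $\eta,c>0$ with the following property. If $|\hat r-r|\le\eta$ for all allowed $r$, then every configuration $Y$ satisfies
\[
E_{\hat V}(Y)\ge-\frac Z2|Y|+c\big(b_{\ell,\eps}(Y,\cX)+f(Y)+S(Y)\big).
\]
\end{proposition}

\begin{proof}
Let $Y_0$ be the set of particles that lie in no forbidden pair. Call a particle \emph{regular} if it belongs to $Y_0$ and has $Z$ bonds within $Y_0$. Let $i(Y)$ be the number of other particles. By \eqref{eq:degree}, there are at most $(Z|Y|-i(Y))/2$ bonds within $Y_0$. There are at most $C_0f(Y)$ further bonds. Hence
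\begin{equation}\label{eq:basic}
E_{\hat V}(Y)\ge-\frac Z2|Y|+\frac12i(Y)+f(Y)+\kappa S(Y).
\end{equation}

Let $B_\eta$ consist of the particles that are not regular, together with the endpoints of pairs whose length lies in some allowed $I_r$ and differs from $r$ by more than $2\eta$. We claim that, for suitable $\eta$ and $\ell'$ independent of $Y$, every defect lies within distance $\ell'$ of $B_\eta$.

Otherwise there are configurations $Y_j$ with a defect at $0$ and no particle of $B_{1/j}$ in $B(0,j)$. The particles in this ball are more than $r_0/2$ apart, so a subsequence converges locally to a set containing $0$. In the limit, every distance less than $R$ is allowed and every star has at least $Z+1$ points. By Proposition \ref{prop:stars}, the limit is congruent to a member of $\cX$. So $0$ has an $(\ell,\eps)$-chart in $Y_j$ for large $j$ in the subsequence, a contradiction.

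If $|\hat r-r|\le\eta$ for all $r$, then $|B_\eta|\le i(Y)+2S(Y)/\eta^2$. The claim and Lemma \ref{lem:count} give $b_{\ell,\eps}(Y,\cX)\le C(i(Y)+f(Y)+S(Y))$. Now apply \eqref{eq:basic}.
\end{proof}

In case (A), taking $\hat r=r$ shows that $V$ crystallizes to $X$. This is the first assertion of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:aperiodic}]
By a theorem of Berger \cite{Ber66}, there is a finite alphabet with relations $M_1,M_2$ that admits a tiling of $\ZZ^2$, but none invariant under a subgroup of finite index. Let $M_k$ be equality for $k\ge3$. Give each letter a second component in $\ZZ/3$, required to increase by one along each $a_k$. We are then in case (B), and no tiling is invariant under a subgroup of finite index in $\Lambda$.

Take $V$ as in \eqref{eq:V} and $e=-Z/2$. The proof of Lemma \ref{lem:consequences} applies, with Proposition \ref{prop:lower} in place of \eqref{eq:cryst}. In its last step we also pass to a convergent subsequence of tilings. This gives the estimate for the minimum, and shows that a crystal with energy at most $e$ per particle is congruent to some $X_\tau$. By Lemma \ref{lem:symmetry}, a translation that preserves $X_\tau$ lies in $\Lambda$, and so preserves $\tau$. Hence no $X_\tau$ is a crystal.
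\end{proof}

\section{The Rigidity Theory of Perturbed Potentials}\label{sec:perturb}
In this section we are in case (A). After a perturbation, the pairs of a crystal can in general no longer all sit at the bottoms of their wells. The energy then has a term linear in the changes of length. We will write the coefficients of this term as a sum of stresses on bounded frameworks, which shows that it is really of second order.

Fix $R'>R+\delta$ with $R'\notin D(X)$. Let $\cE$ be the set of pairs in $X$ of length less than $R'$, and call a pair \emph{short} if its length is less than $R$. For $\hat X\in\Cr$ near $X$, each $x\in X$ has a corresponding point $\hat x\in\hat X$. By Lemma \ref{lem:labels}, all pairs of length $r$ in $X$ have a common length $\hat r$ in $\hat X$. Let $\Gamma$ be the symmetry group of $X$. It follows that each $\gamma\in\Gamma$ induces a symmetry of $\hat X$. By Lemma \ref{lem:symmetry}, $[\Gamma:\Lambda]\le2$.

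\begin{lemma}\label{lem:balls}
For $x\in X$ and $\ell\ge R$, the short pairs make $X\cap B(x,\ell)$ infinitesimally rigid.
\end{lemma}

\begin{proof}
Let $u$ have zero strain, and let $z\in B(x,\ell)$. The set $B(x,\ell)\cap B(z,\rho)$ contains a ball of radius $\rho/2$, and hence an affinely spanning subset of $X$. All pairs in $B(z,2\rho)$ are short. So on $X\cap B(x,\ell)\cap B(z,2\rho)$, the displacement $u$ agrees with a unique trivial one. These trivial displacements coincide for centers $z$ at distance at most $\rho$, and hence for all $z$.
\end{proof}

Differentiating the parameters $(a,p)$ gives the \emph{periodic displacements} of $\hat X$. Their strains form a subspace $T(\hat X)\subset\RR^{\cE/\Lambda}$. All pairs among $p_1,\dots,p_n,p_1+a_1,\dots,p_1+a_d$ are short, so only trivial periodic displacements have zero strain on the short pairs. In particular, $\dim T(\hat X)$ is constant.

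Write $K_x=X\cap B(x,\ell)$, with the edges it inherits from $\cE$.

\begin{lemma}\label{lem:stress}
For each sufficiently large $\ell$ there is $C$ such that the following holds for all $\hat X$ near $X$. Let $t:\cE\to\RR$ be $\Gamma$-invariant and, as a function on $\cE/\Lambda$, orthogonal to $T(\hat X)$. Then there are stresses $\sigma^x$ of the frameworks $K_x$, placed as in $\hat X$, such that
\[
\sum_{x\in X}\sigma^x_e=t_e,\qquad \sigma^{\gamma x}_{\gamma e}=\sigma^x_e\quad(\gamma\in\Gamma),\qquad |\sigma^x_e|\le C\max|t|.
\]
\end{lemma}

\begin{proof}
Put $K=K_{p_1}$, and let $\Sigma(\hat X)$ be its space of stresses when it is placed as in $\hat X$. Let $\pi$ be the map that sums a function on the edges of $K$ over each $\Lambda$-orbit. Then $\pi\Sigma(\hat X)\subset T(\hat X)^\perp$. We first show that equality holds at $X$.

A vector orthogonal to $\pi\Sigma(X)$ is a $\Lambda$-invariant function on $\cE$ whose restriction to $K$ is a strain $\partial u$. We must show that it lies in $T(X)$. For each $k$, the displacement $u(x+a_k)-u(x)$ has zero strain on $X\cap B(p_1,\ell-\rho)$. By Lemma \ref{lem:balls} it equals $A_kx+c_k$ there, with $A_k$ skew-symmetric. Computing $u(p_1+a_j+a_k)$ in two ways gives $A_ka_j=A_ja_k$. So $\langle A_ka_j,a_i\rangle$ is symmetric in $j,k$ and antisymmetric in $i,j$, which forces it to vanish. Thus $u(x+a_k)=u(x)+c_k$ on this ball.

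If $\ell$ is large, the ball contains a box of cells about $0$ in which every orbit of $\cE$ is represented. On that box, $u$ is the periodic displacement given by $\dot a_k=c_k$ and $\dot p_i=u(p_i)$. This proves equality at $X$.

By Lemma \ref{lem:balls}, $\dim\Sigma(\hat X)$ is constant near $X$. So both $\Sigma(\hat X)$ and $T(\hat X)^\perp$ vary continuously, and $\pi$ remains onto, with a uniformly bounded right inverse. Choose $\sigma\in\Sigma(\hat X)$ with $\pi\sigma=t$ and $\max|\sigma|\le C\max|t|$. The translates of $\sigma$ by $\Lambda$ sum to $t$. Since $\Gamma$ acts on $\hat X$ by symmetries and preserves $t$, we may take
\[
\sigma^x=\frac1{[\Gamma:\Lambda]}\sum_{\gamma\in\Gamma:\ \gamma p_1=x}\gamma\sigma.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:perturb}
Let $U$ be a $C^2$ function supported in $[0,R']$, and let $\hat X$ be a critical point of $e_{V+U}$ on $\Cr$. If $\theta=\|U\|_{C^2}+|\hat X-X|$ is small enough, then $V+U$ crystallizes to $\hat X$. Here $|\hat X-X|$ is the distance between the parameters.
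\end{proposition}

\begin{proof}
Fix $\ell\ge4R'$ as in Lemma \ref{lem:stress}. Then fix $\eps<\min(\delta,1)/2$ so small that Lemma \ref{lem:quant} applies to every $K_x$ with its short pairs, and that distinct elements of $D(X)\cup\{0,R,R'\}$ in $[0,6\ell]$ differ by more than $4\eps$. From now on, constants are independent of $Y$, $U$ and $\hat X$.

Define $\hat V$ and $S=S(Y)$ using the lengths $\hat r$ of $\hat X$. Put $f=f(Y)$ and $b=b_{3\ell,\eps}(Y,\{X\})$. Call a particle \emph{good} if it has a $(3\ell,\eps)$-chart for $X$. For small $\theta$, Proposition \ref{prop:lower} gives
\begin{equation}\label{eq:ref}
E_{\hat V}(Y)\ge e_{\hat V}(\hat X)|Y|+c(b+f+S).
\end{equation}
Let $F=V+U-\hat V$. On each allowed $I_r$, this is $U$ plus an affine function with coefficients $O(\theta)$. Elsewhere it is $U$. We will prove that
\begin{equation}\label{eq:error}
E_F(Y)=e_F(\hat X)|Y|+O\big(\theta(b+f+S)\big).
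\end{equation}

\emph{Step 1: weights on $X$.} For $e\in\cE$ of length $r$, put $t_e=F'(\hat r)=O(\theta)$. This function is $\Gamma$-invariant. Since $\hat V'(\hat r)=0$, we have $t_e=(V+U)'(\hat r)$, and criticality says that $t$ is orthogonal to $T(\hat X)$. Take $\sigma^x$ from Lemma \ref{lem:stress}. Also, for $e\in\cE$, let $w^x_e$ be the number of endpoints of $e$ in the star of $x$, divided by $2(Z+1)$. These weights are $\Gamma$-equivariant and supported on $K_x$. Each point lies in $Z+1$ stars, and each star contains $|W|$ points of each coset of $\Lambda$. Hence
\begin{equation}\label{eq:weights}
\sum_xw^x_e=1,\qquad \sum_ew^x_e\,F(|e|_{\hat X})=e_F(\hat X).
\end{equation}

\emph{Step 2: weights on $Y$.} Let $y_1,y_2$ be good particles, possibly equal, at distance at most $\ell+1$. Let $\phi_1,\phi_2$ be charts at them, centered at $x_1,x_2$. Then $\phi_2(K_{x_2})$ lies in the image of $\phi_1$. The map $\phi_1^{-1}\phi_2:K_{x_2}\to X$ changes distances by at most $4\eps$, so it preserves them. By Lemma \ref{lem:symmetry},
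\begin{equation}\label{eq:transition}
\phi_2=\phi_1\circ\gamma\quad\text{on }K_{x_2},\qquad\text{for some }\gamma\in\Gamma.
\end{equation}

For a good particle $y$ with a chart $\phi$ centered at $x$, call $\phi(K_x)$ the \emph{patch} of $y$. Use $\phi$ to transport the edges of $K_x$ and the weights $w^x,\sigma^x,t$ to the patch. By \eqref{eq:transition}, the resulting weights $w^y,\sigma^y,t$ do not depend on the chart. If an edge $e$ of a patch comes from a pair of length $r$, put $s_e=|e|-\hat r$. Each pair of particles lies in a bounded number of patches.

Call a pair of length at most $R'$ \emph{interior} if all particles within distance $\ell+1$ of its endpoints are good. By \eqref{eq:transition}, all the patches containing an interior pair $e$ can be read in a single chart at an endpoint of $e$. Therefore
\[
\sum_{y\text{ good}}w^y_e=1,\qquad \sum_{y\text{ good}}\sigma^y_e=t_e.
\]
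By two applications of Lemma \ref{lem:count}, only $O(b+f)$ pairs of length at most $R'$ fail to be interior. On an edge of a patch we have $F(|e|)=F(\hat r)+t_es_e+O(\theta s_e^2)$. Using \eqref{eq:weights}, we obtain
\begin{equation}\label{eq:expand}
E_F(Y)=\sum_{y\text{ good}}\Big(e_F(\hat X)+\sum_e\sigma^y_es_e+O\Big(\theta\sum_es_e^2\Big)\Big)+O\big(\theta(b+f)\big),
\end{equation}
where the inner sums run over the edges of the patch of $y$.

\emph{Step 3: the linear term is of second order.} Let $S_y$ be the sum of $s_e^2$ over the short edges of the patch of $y$. Then $\sum_yS_y=O(S)$. By Lemma \ref{lem:quant}, a congruent copy of the patch differs from the placement of $K_x$ in $\hat X$ by a displacement $u$ with $|u|^2=O(S_y)$. Every edge of the patch satisfies $s_e=\partial u(e)+O(|u|^2)$. Since $\sigma^x$ is a stress of size $O(\theta)$, this gives
\[
\sum_e\sigma^y_es_e=O(\theta S_y),\qquad \sum_es_e^2=O(S_y).
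\]
As $e_F(\hat X)=O(\theta)$, estimate \eqref{eq:error} follows from \eqref{eq:expand}. Adding \eqref{eq:ref}, we find for small $\theta$ that
\begin{equation}\label{eq:final}
E_{V+U}(Y)\ge e_{V+U}(\hat X)|Y|+\frac c2(b+f+S).
\end{equation}

\emph{Step 4: charts for $\hat X$.} Now fix $\hat X$, and let $\ell_1,\eps_1$ be arbitrary. It remains to bound $b_{\ell_1,\eps_1}(Y,\{\hat X\})$ by a multiple of $b+f+S$. We repeat the compactness argument of Proposition \ref{prop:lower}. This time $B_\eta$ consists of the particles that are not good, together with the good particles with $S_y>\eta^2$, so that $|B_\eta|\le b+O(S/\eta^2)$. What must be shown is that a nonempty set $Y_\infty$, in which every point $y$ is good and has $S_y=0$, is congruent to $\hat X$.

By Lemma \ref{lem:quant}, a chart at $y\in Y_\infty$ is given on $K_x$ by $x'\mapsto g_y(\hat x')$ for an isometry $g_y$. So $Y_\infty$ agrees with $g_y\hat X$ in $B(y,\ell/2)$. Let $y'$ be another point of $Y_\infty$ in this ball. The two patches overlap in an affinely spanning set. By \eqref{eq:transition}, $g_y^{-1}g_{y'}$ is therefore the symmetry of $\hat X$ induced by some $\gamma\in\Gamma$, and $g_{y'}\hat X=g_y\hat X$. The points of $g_y\hat X$ are connected by steps of length at most $\ell/2$, and the balls of that radius about them cover $\RR^d$. Hence $Y_\infty=g_y\hat X$.
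\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the second assertion remains, and we may enlarge $R'$ to meet the conditions of this section. Near $X$,
\[
e_V(\hat X)=-\frac Z2+\frac\kappa n\sum_{e\in\cE/\Lambda\text{ short}}\big(|e|_{\hat X}-|e|_X\big)^2.
\]
Take a small slice through $X$ in $\Cr$ that is complementary to the orbit of the isometry group. Only trivial periodic displacements have zero strain on the short pairs, so $X$ is a strict local minimum of $e_V$ on the slice. Hence $e_{V+U}$ has a local minimum $\hat X$ on the slice, which tends to $X$ as $\|U\|_{C^2}\to0$. By invariance under isometries, $\hat X$ is a critical point in $\Cr$. Apply Proposition \ref{prop:perturb}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Let $X$ be generic and let $\hat X$ be any crystal near $X$. Choose a smooth function $\psi$, supported in $(-\delta,\delta)$ and equal to $1$ near $0$, and put
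\[
U(s)=\kappa\sum_{r\text{ allowed}}\psi(s-r)\big((s-\hat r)^2-(s-r)^2\big).
\]
Then $\|U\|_{C^2}=O(|\hat X-X|)$, and $(V+U)'$ vanishes on $D(\hat X)$. By Proposition \ref{prop:perturb}, $V+U$ crystallizes to $\hat X$ for all $\hat X$ in an open neighborhood of $X$. The union of these neighborhoods over all generic $X$ is open, dense and of full measure. Crystals with the same radial distribution have the same energy per particle, so the last assertion follows from Lemma \ref{lem:consequences}.
\end{proof}

\section{Open Questions}\label{sec:open}
Our results suggest several further problems.
\begin{enumerate}
\item Which nongeneric crystals are ground states? By Lemma \ref{lem:consequences}, such a crystal must be determined by its radial distribution. Our method says nothing about an exactly cubic crystal.
\item How few wells suffice? Our construction uses one for each distance of $X$ below $R$, and we have not tried to make $R$ small.
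\item Does Theorem \ref{thm:main} hold for perturbations with a power-law tail? One approach would be to track how the constants in Lemmas \ref{lem:stress} and \ref{lem:quant} grow with the range.
\item Is a large minimizer a single crystal? A bound of order $N^{1-1/d}$ on the number of defects leaves room for several grains.
\end{enumerate}

\appendix
\section*{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}
\subsection{Two Elementary Estimates}

\begin{lemma}\label{lem:count}
For $r,\ell>0$ there is $C$ with the following property. Suppose a configuration $Y$ has at most $f$ pairs of length at most $r$, and let $B\subset Y$. Then at most $C(|B|+f)$ pairs of length at most $\ell$ meet $B$, and at most $C(|B|+f)$ particles lie within distance $\ell$ of $B$.
\end{lemma}

\begin{proof}
Partition $\RR^d$ into congruent cubes of diameter $r$. Let $n_Q$ and $b_Q$ count the particles of $Y$ and of $B$ in a cube $Q$. Then $\sum_Q\binom{n_Q}2\le f$, and
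\[
b_Qn_{Q'}\le b_Q+b_Q^2+\max(n_{Q'}-1,0)^2\le2b_Q+2\binom{n_Q}2+2\binom{n_{Q'}}2.
\]
Sum over cubes $Q,Q'$ at distance at most $\ell$. Each cube occurs a bounded number of times, which proves the first bound. The second follows from the first.
\end{proof}

\begin{lemma}\label{lem:quant}
Let a framework with placement $z_0$ be infinitesimally rigid. There are $\eps,C>0$ such that, for any placements $z,z_1$ pointwise within $\eps$ of $z_0$, some isometry $g$ satisfies
\[
|gz-z_1|^2\le C\sum_e\big(|e|_z-|e|_{z_1}\big)^2.
\]
\end{lemma}

\begin{proof}
Choose $g$ to minimize the Euclidean norm of $u=gz-z_1$, so that $|u|=O(\eps)$. By minimality, $u$ is orthogonal to $A(z_1+u)+c$ for all skew-symmetric $A$ and all $c$. Since $\langle u,Au\rangle=0$, it is orthogonal to the trivial displacements of $z_1$. Infinitesimal rigidity then gives $|\partial u|\ge c_1|u|$ at $z_1$, with $c_1>0$ uniform for $z_1$ near $z_0$. Finally, $|e|_z-|e|_{z_1}=\partial u(e)+O(|u|^2)$, and the error is absorbed when $\eps$ is small.
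\end{proof}

\subsection{A Lemma from Real Algebraic Geometry}

\begin{lemma}\label{lem:hypersurface}
For $r>0$ there is $C=C(d,r)$ with the following property. Suppose that $Y$ lies in a ball of radius $\rho\ge1$, that its points are at least $r$ apart, and that a nonzero polynomial of degree at most four vanishes on $Y$. Then $|Y|\le C\rho^{d-1}$.
\end{lemma}

\begin{proof}
Consider the zero set of a nonzero polynomial of degree at most $k$ on $\RR^d$. By a theorem of Wongkew \cite{Won93}, the points of a ball of radius $\rho'$ that lie within distance $s\le\rho'$ of this set have volume at most $C(d,k)\,s\,(\rho')^{d-1}$. Apply this with $s=r/2$ and $\rho'=\rho+r$. The open balls of radius $r/2$ about the points of $Y$ are disjoint and lie in that region.
\end{proof}

\end{document}
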